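\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hook}{\lrcorner\,}

\begin{document}

\title{Torsion-free $G_2$-structures and $\Spin(7)$-structures\\ on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every $G_2$-structure on a connected non-compact $7$-manifold can be deformed to a torsion-free one with holonomy $G_2$. On a compact manifold with non-empty boundary, the cohomology classes of both the $3$-form $\varphi$ and its dual $4$-form $\psi$ can be prescribed arbitrarily. We then use co-closed $G_2$-structures to prove that torsion-free $\Spin(7)$-structures on open $8$-manifolds satisfy the parametric $h$-principle in every cohomology class.
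\end{abstract}

\section{Introduction}

Since Bryant \cite{Bryant87} showed that metrics with holonomy $G_2$ and $\Spin(7)$ exist, a central problem has been to find out which manifolds carry them. A $G_2$-structure on a $7$-manifold is given by a positive $3$-form $\varphi$, with dual $4$-form $\psi$, and it exists precisely when the manifold is spin. It is torsion-free if
\begin{equation}\label{tf}
d\varphi=0,\qquad d\psi=0,
\end{equation}
and then its metric is Ricci-flat, with holonomy contained in $G_2$. One would like to know when a given $G_2$-structure can be deformed to a solution of (\ref{tf}). This question motivates Bryant's Laplacian flow of closed $G_2$-structures \cite{Bryant05}, the Laplacian coflow of Karigiannis, McKay and Tsui \cite{KMT}, and Grigorian's modified coflow
\begin{equation}\label{coflow}
\frac{d\psi}{dt}=\Delta_\psi\psi+2d\bigl((A-\operatorname{Tr}T)\varphi\bigr)
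\end{equation}
of co-closed $G_2$-structures \cite{Grigorian}, in which $T$ is the torsion tensor and $A$ is a constant. The Laplacian flow, and the flow (\ref{coflow}) with $A=0$, converge if they start close to a torsion-free structure in the same cohomology class \cite{LotayWei,BedulliVezzoni}. They have not so far given a topological criterion for (\ref{tf}) to be solvable.

Each of the two equations (\ref{tf}) is underdetermined on its own, and can be studied using Gromov's $h$-principle \cite{Gromov,EM}. On an open manifold any $G_2$-structure can be deformed to a closed one, and Crowley and Nordstr\"om \cite{CN} proved that on any manifold it can be deformed to a co-closed one. Together, however, the equations are elliptic modulo diffeomorphisms. Their solutions are real analytic and cannot be cut off, so the usual $h$-principles do not apply. The closest earlier result for torsion-free structures that we know of concerns products: a real analytic co-closed $G_2$-structure on $N$ extends by Hitchin's flow to a torsion-free $\Spin(7)$-structure near $N\subset N\times\R$ \cite{Hitchin,Bryant10,CN}. For smooth data such an extension need not exist \cite{Bryant10}.

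In this paper we solve the existence problem for both exceptional holonomy groups on all open manifolds, where \emph{open} means connected, non-compact and without boundary. In dimension $7$ we prove that every $G_2$-structure on an open manifold is homotopic to a torsion-free one with holonomy $G_2$. If instead $W$ is compact and connected with non-empty boundary, then every pair of classes
\begin{equation}
([\varphi],[\psi])\in H^3(W,\R)\times H^4(W,\R)
\end{equation}
is realized by a holonomy $G_2$ structure in each homotopy class. In dimension $8$ we prove that, for any open manifold $M$ and any $c\in H^4(M,\R)$, the inclusion
\begin{equation}
\{\text{torsion-free $\Spin(7)$-structures in the class }c\}\subset\{\Spin(7)\text{-structures}\}
\end{equation}
is a weak homotopy equivalence. In particular, an open manifold of dimension $7$ or $8$ has a metric with holonomy $G_2$ or $\Spin(7)$, respectively, if and only if it is spin. These metrics are in general incomplete, and we do not solve the existence problem on closed manifolds. On a closed $7$-manifold we obtain co-closed $G_2$-structures whose torsion is confined to any given ball.

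Several of the ideas have antecedents. Pulling back a geometric structure by an immersion of an open manifold is a standard use of immersion theory \cite{Phillips,Gromov}. The deformation theory of $G_2$-manifolds with boundary was initiated by Donaldson \cite{Donaldson}, and we use the absence of Killing fields in the way familiar from the scalar curvature equation \cite{FM,Corvino}. Our induction over handles follows the scheme of Forstneri\v c and Slapar \cite{FS} for Stein structures.

The paper is organized as follows. Section \ref{secprelim} collects the properties of $G_2$- and $\Spin(7)$-structures that we need. In Section \ref{secimm} we immerse every open spin $7$-manifold into one compact $G_2$-manifold, in such a way that $\varphi$ and $\psi$ become exact. In Section \ref{secdef} we show that these two classes can then be varied freely, and in Section \ref{secG2} we deduce the existence theorem for $G_2$. The $h$-principle for $\Spin(7)$ is proved in Section \ref{secspin}.

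\section{$G_2$-structures, $\Spin(7)$-structures and torsion}\label{secprelim}

We refer to \cite{Joyce,Bryant05} for the following facts. A positive $3$-form $\varphi$ on a $7$-manifold defines a metric $g$, an orientation, a spin structure and the $4$-form $\psi=\Theta(\varphi)=\ast\varphi$. The $4$-forms that arise in this way are also called positive. They form an open orbit of $GL(7,\R)$, and $\psi$ together with the orientation determines $\varphi$. With respect to the splitting $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$, the derivative of $\Theta$ is
\begin{equation}
D\Theta(\chi)=\ast J\chi,\qquad J=\tfrac43\pi_1+\pi_7-\pi_{27}.
\end{equation}
If $\varphi$ is closed, then $\ast d\psi\in\Lambda^2_{14}$. Hence for every vector field $Y$,
\begin{equation}\label{bianchi}
d\Theta(\varphi)\wedge(Y\hook\varphi)=0\qquad\text{whenever }d\varphi=0 .
\end{equation}
A unit covector $\xi$ defines an $SU(3)$-structure $(\omega,\rho+i\hat\rho)$ on $\xi^\perp$, with
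\begin{equation}\label{su3}
\varphi=\xi\wedge\omega+\rho,\qquad \psi=\tfrac12\omega^2-\xi\wedge\hat\rho .
\end{equation}

Up to a choice of metric, the $G_2$-structures that induce a given spin structure correspond to unit spinors modulo sign. An open $7$-manifold has the homotopy type of a complex of dimension at most $6$, and $S^7$ is $6$-connected. Thus two $G_2$-structures on an open manifold are homotopic if they induce the same orientation and spin structure.

\begin{lemma}\label{lemsymbol}
Let $\xi\neq0$. Suppose a $3$-form $\chi$ satisfies $\xi\wedge\chi=0$ and $\xi\hook J\chi=0$, and is orthogonal to $\xi\wedge(v\hook\varphi)$ for all vectors $v$. Then $\chi=0$.
\end{lemma}

\begin{proof}
Take $|\xi|=1$ and write $\chi=\xi\wedge\beta$ with $\beta\in\Lambda^2\xi^\perp$. By (\ref{su3}), $\beta$ is orthogonal to $\omega$ and to all $v\hook\rho$, so it lies in $\mathfrak{su}(3)$. This representation of $SU(3)$ does not occur in $\Lambda^3_1\oplus\Lambda^3_7$. Hence $\chi\in\Lambda^3_{27}$, and $0=\xi\hook J\chi=-\beta$.
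\end{proof}

We will need the relative form of the $h$-principle of Crowley and Nordstr\"om \cite{CN}, for which see also Mayther \cite{Mayther}. Throughout, $P$ is a closed ball of any dimension, possibly a point, and families indexed by $p\in P$ are continuous in the weak $C^\infty$ topology.

\begin{proposition}\label{propcc}
Let $A$ be a closed subset of a $7$-manifold $N$. Suppose $\psi_p$ are positive $4$-forms and $\Omega_p$ are closed $4$-forms, and that they agree near $(A\times P)\cup(N\times\partial P)$. Then there are $3$-forms $\beta_p$ and a homotopy through positive forms from $\psi_p$ to $\Omega_p+d\beta_p$, such that near this set $\beta_p=0$ and the homotopy is constant.
\end{proposition}

\begin{proof}
Open ample first order relations satisfy the relative parametric $h$-principle \cite{Gromov}, \cite[Chapter 18]{EM}. Positivity of $\Omega_p+d\beta$ is an open relation on the $1$-jet of $\beta$, and $\psi_p$ gives a formal solution which is the jet of $\beta=0$ near the set in question. For ampleness we must show that, for positive $\psi$ and $\xi\ne0$, the component $\mathcal{C}$ of $\psi$ in the set of positive forms in $\psi+\xi\wedge\Lambda^3$ has the whole of this affine space as its convex hull.

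Use (\ref{su3}) and take $\frac12\omega^2$ as the origin. Rescaling the direction of $\xi$ shows that $\mathcal C$ is an open cone. Rotating the phase of $\rho+i\hat\rho$ shows that it contains two opposite points. So its convex hull is an open cone containing the origin.
\end{proof}

A $\Spin(7)$-structure on an oriented $8$-manifold is a $4$-form $\Phi$ which at each point lies in the $GL^+(8,\R)$-orbit $\mathcal{A}$ of the Cayley form. It is torsion-free if and only if $d\Phi=0$. Its pull-back to any hypersurface is a positive $4$-form, so hypersurfaces in the torsion-free case carry co-closed $G_2$-structures. The self-dual and anti-self-dual forms decompose as
\begin{equation}
\Lambda^4_+=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27},\qquad \Lambda^4_-=\Lambda^4_{35}.
\end{equation}
The normal space of $\mathcal A$ at $\Phi$ is $\Lambda^4_{27}$, and the infinitesimal action on $\Phi$ identifies the traceless symmetric endomorphisms with $\Lambda^4_-$. For $\xi\neq0$, no non-zero form divisible by $\xi$ is anti-self-dual, so by counting dimensions
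\begin{equation}\label{split}
\Lambda^4=\Lambda^4_-\oplus(\xi\wedge\Lambda^3).
\end{equation}

Finally, a Ricci-flat metric of class $C^2$ is real analytic in harmonic coordinates \cite{DK}, and hence so are its parallel forms. For a real analytic connection, the holonomy algebra is spanned by the curvature and its covariant derivatives at any one point. It follows that the holonomy algebra does not change on passing to an open subset, and that a local parallel section extends to the universal cover (compare \cite{Nomizu}). Note also that, by the Ambrose--Singer theorem, the dimension of the holonomy algebra cannot drop under a sufficiently $C^2$-small change of the metric on a compact domain.

\section{Immersions into a compact $G_2$-manifold}\label{secimm}

Let $q=\frac12p_1$ be the generator of $H^4(B\Spin(7),\Z)$, which reduces modulo $2$ to $w_4$. Since $\pi_i\Spin(7)=0$ for $i=4,5,6$, spin bundles of rank $7$ over a complex of dimension at most $6$ are classified by $q$. Let $\iota$ generate $H^4(S^4,\Z)$.

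\begin{lemma}\label{lemtarget}
There is a closed simply connected $7$-manifold $Z$ with a torsion-free $G_2$-structure $\varphi_Z$ of holonomy $G_2$, and a map $\sigma:S^4\to Z$, such that
\begin{equation}
\sigma^*q(Z)=2\iota,\qquad \sigma^*[\psi_Z]=0 .
\end{equation}
Moreover, no open subset of $Z$ has a non-zero Killing field.
\end{lemma}

\begin{proof}
There exist closed $2$-connected manifolds $Z$ with holonomy $G_2$ such that $H^4(Z,\Z)$ is free of rank at least $3$ and $p_1(Z)$ is $4$ times a primitive class \cite{CHNP}. An example with $H^4\cong\Z^{97}$ is also given in \cite{CGN}. Thus $q(x_0)=2$ for some $x_0\in H_4(Z,\Z)$.

By \cite[Section 10.4]{Joyce}, the classes $[\varphi]$ of nearby torsion-free structures fill an open set. The derivative of $[\varphi]\mapsto[\psi]$ is the isomorphism $\ast J$ of harmonic forms, so the classes $[\psi]$ also fill an open set $\mathcal O$. All these structures have holonomy $G_2$, since $Z$ is simply connected.

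Choose a rational class $b_0\in\mathcal O$, a non-zero $y\in H_4(Z,\Z)$ with $q(y)=b_0(y)=0$, and a real class $c$ with $c(y)=1$. For large $k$ set
\begin{equation*}
x_k=x_0+ky,\qquad b_k=b_0-\frac{b_0(x_0)}{c(x_0)+k}\,c .
\end{equation*}
Then $q(x_k)=2$, $b_k(x_k)=0$ and $b_k\in\mathcal O$. Take $\varphi_Z$ with $[\psi_Z]=b_k$. As $Z$ is $2$-connected, $\pi_4(Z)\to H_4(Z,\Z)$ is onto, so $x_k$ is represented by a map $\sigma$.

A local Killing field extends to $Z$ by \cite{Nomizu}. It is then parallel by Bochner's theorem, and so vanishes because the holonomy is $G_2$.
\end{proof}

\begin{proposition}\label{propimm}
Let $\varphi_0$ be a $G_2$-structure on an open $7$-manifold $M$. Then there is an immersion $u:M\to Z$ such that $u^*\varphi_Z$ is homotopic to $\varphi_0$, and both $u^*\varphi_Z$ and $u^*\psi_Z$ are exact.
\end{proposition}

\begin{proof}
Consider the Wu classes $v_k$, defined using the duality between $H^k(M,\Z_2)$ and $H_c^{7-k}(M,\Z_2)$. We have $v_1=v_2=v_3=0$ because $M$ is spin, and $v_k=0$ for $k\geq4$ for degree reasons. Hence $w_4=0$, and $q(M)=2x$ for some $x\in H^4(M,\Z)$. For any $y\in H^1_c(M,\Z_2)$, the Cartan formula gives
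\begin{equation*}
(Sq^2x)\,y=Sq^2(xy)+Sq^1x\,Sq^1y+x\,Sq^2y=0,
\end{equation*}
since $v_2=0$, $x$ is integral and $y$ has degree $1$. So $Sq^2x=0$. On a complex of dimension at most $6$, this is the only obstruction to finding a map $f:M\to S^4$ with $f^*\iota=x$.

Now $(\sigma\circ f)^*q(Z)=q(M)$, so $\sigma\circ f$ is covered by a fibrewise isomorphism $TM\to TZ$ which preserves the orientations and spin structures. Since $M$ is open, any fibrewise isomorphism is homotopic through such maps to the differential of an immersion $u$ \cite{Phillips}. Then $u^*\varphi_Z$ and $\varphi_0$ induce the same orientation and spin structure, so they are homotopic. The forms are exact because $u\simeq\sigma\circ f$, $H^3(S^4)=0$ and $\sigma^*[\psi_Z]=0$.
\end{proof}

\section{Deformations of $\varphi$ and $\psi$}\label{secdef}

In this section $\varphi$ is a torsion-free $G_2$-structure on an open manifold $M$, and we assume that no open subset of $M$ has a non-zero Killing field. Let $W\subset M$ be a compact connected domain with smooth boundary. Let $W^+$ be the union of $W$ and a closed exterior collar, and let $C$ be the interior of this collar. We work in the $L^2$ Sobolev spaces $H^s$ and fix $m=7$, so that $H^m(W)$ is an algebra contained in $C^3(W)$.

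For a vector field $Y$, a $2$-form $\alpha$ and a $4$-form $\beta$, define the $3$-forms
\begin{equation}
KY=\Lie_Y\varphi=d(Y\hook\varphi),\qquad L(\alpha,\beta)=Jd\alpha+d^*\beta .
\end{equation}
The formal adjoint of $L$ is $L^*w=(d^*Jw,dw)$. Both $KY$ and $\ast JKY=\Lie_Y\psi$ are closed, so
\begin{equation}\label{complex}
L^*K=0,\qquad K^*L=0 .
\end{equation}
The variation of the metric induced by $KY$ is $\Lie_Yg$. Hence $K$ has injective symbol and no local kernel, and the Dirichlet problem for $K^*K$ is uniquely solvable on $W$ and on $W^+$.

By Lemma \ref{lemsymbol}, the operator
\begin{equation}
\Box=LL^*+KK^*
\end{equation}
is strongly elliptic, and it has real analytic coefficients. Its Dirichlet problem on $W^+$ is also uniquely solvable. Indeed, an element of the kernel is annihilated by $L^*$ and $K^*$, and so is its extension by zero to $M$. This extension is therefore real analytic, and so vanishes.

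The identity $K^*L=0$ prevents $L$ from being surjective. We will show that it is the only obstruction. Let
\begin{equation}
\mathcal N=\{e\in H^m(W,\Lambda^3):K^*e=0\}.
\end{equation}

\begin{lemma}\label{lemext}
There is a bounded linear map which extends each $e\in\mathcal N$ to a form $\tilde e\in H^m(W^+,\Lambda^3)$ with $K^*\tilde e=0$.
\end{lemma}

\begin{proof}
For any integer $s$, Ne\v cas' inequality \cite{Necas} states that
\begin{equation*}
\|f\|_{s}\le c\,(\|\nabla f\|_{s-1}+\|f\|_{s-1})\qquad\text{for }f\in H^s(C).
\end{equation*}
Recall that $\nabla^2Y$ is a linear combination of the components of $\nabla\Lie_Yg$ and a curvature term applied to $Y$. Applying the inequality to $Y$ and to $\nabla Y$ thus gives
\begin{equation*}
\|Y\|_{1-m}\le c\,(\|KY\|_{-m}+\|Y\|_{-m})\qquad\text{on }C.
\end{equation*}
Since $K$ has no kernel on $C$, the last term can be dropped by the usual compactness argument. By duality, $K^*:H^m_0(C)\to H_0^{m-1}(C)$ is onto, and has a bounded right inverse.

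Now use a bounded extension operator to extend $e$ to $e_1\in H^m$, with support in the interior of $W^+$. As $K^*e_1$ vanishes on $W$, it lies in $H_0^{m-1}(C)$. So $K^*e_1=K^*e_2$ with $e_2\in H^m_0(C)$, and we take $\tilde e=e_1-e_2$.
\end{proof}

\begin{lemma}\label{lemcoker}
Suppose $w\in H^{-m}(M,\Lambda^3)$ is supported in $W$ and $L^*w=0$. Then $w=KY$ for a vector field $Y\in H^{1-m}$ supported in $W$.
\end{lemma}

\begin{proof}
We work on the interior $U$ of $W^+$. Using the Dirichlet Green's operator, solve $K^*KY_1=K^*w$. Then $Y_1\in H^{1-m}_{\rm loc}(U)$, and $Y_1$ is smooth on $C$. By (\ref{complex}), $w'=w-KY_1$ satisfies $\Box w'=0$, so it is real analytic. Let $h$ be the variation of the metric induced by $w'$. The equation
\begin{equation}\label{killing}
\Lie_Yg=h
\end{equation}
has the solution $-Y_1$ on $C$.

Now (\ref{killing}) prescribes the symmetric part of $\nabla Y$. It also expresses the derivative of the skew part $B$ in terms of the curvature, $Y$ and $\nabla h$. So its solutions correspond to the parallel sections $(Y,B,1)$ of a real analytic connection on $TU\oplus\Lambda^2\oplus\R$, and a local solution extends to the universal cover of $U$. Two local solutions differ by a Killing field, and so agree wherever both are defined. We therefore obtain a real analytic solution $Y_2$ on $U$, with $Y_2=-Y_1$ on $C$.

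The real analytic form $w'-KY_2$ vanishes on $C$, and hence on $U$. Thus $Y=Y_1+Y_2$ has the required properties.
\end{proof}

\begin{proposition}\label{proponto}
Every $e\in H^m(W,\Lambda^3)$ can be written as
\begin{equation}
e=L(\alpha,\beta)+KY,\qquad \alpha,\beta,Y\in H^{m+1}(W),\quad Y|_{\partial W}=0 .
\end{equation}
\end{proposition}

\begin{proof}
By solving the Dirichlet problem $K^*KY=K^*e$, we reduce to showing that the image $\mathcal I\subset\mathcal N$ of $L$ is the whole of $\mathcal N$.

Given $e\in\mathcal N$, let $v\in H^{m+2}(W^+)$ solve the Dirichlet problem $\Box v=\tilde e$. By (\ref{complex}), $K^*K(K^*v)=K^*\tilde e=0$. Interior estimates then bound all derivatives of $K^*v$ on $W$ in terms of $\|e\|_m$. So $Re=(KK^*v)|_W$ defines a compact operator $R$ on $\mathcal N$, and
\begin{equation*}
(1-R)e=L(L^*v)|_W\in\mathcal I .
\end{equation*}
Hence $\mathcal I$ contains a closed subspace of finite codimension in $\mathcal N$, and is itself closed.

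A continuous functional on $H^m(W)$ is a distribution $w\in H^{-m}$ supported in $W$. If it annihilates $\mathcal I$, then $L^*w=0$, so $w=KY$ as in Lemma \ref{lemcoker}. For any $e\in\mathcal N$ we then have
\begin{equation*}
\langle w,e\rangle=\langle KY,\tilde e\rangle=\langle Y,K^*\tilde e\rangle=0 .
\end{equation*}
Therefore $\mathcal I=\mathcal N$ by the Hahn--Banach theorem.
\end{proof}

\begin{theorem}\label{thmopen}
Given $\varepsilon>0$, every pair $(a,b)\in H^3(W,\R)\times H^4(W,\R)$ sufficiently close to $([\varphi],[\psi])$ is realized by a torsion-free $G_2$-structure $\varphi'$ on $W$ with $\|\varphi'-\varphi\|_m<\varepsilon$.
\end{theorem}

\begin{proof}
Choose smooth closed forms $\eta_3$ and $\eta_4$ which represent $a-[\varphi]$ and $b-[\psi]$, and depend linearly on these classes. The forms
\begin{equation*}
\varphi'=\varphi+\eta_3+d\alpha,\qquad \psi'=\psi+\eta_4-\ast d^*\beta
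\end{equation*}
are closed, and lie in the classes $a$ and $b$. Consider the equation
\begin{equation}\label{nonlin}
\ast\bigl(\Theta(\varphi')-\psi'\bigr)+KY=0,\qquad Y|_{\partial W}=0,
\end{equation}
where $\ast$ and $K$ are defined by $\varphi$. The left hand side is a smooth map into $H^m(W)$, and its derivative with respect to $(\alpha,\beta,Y)\in H^{m+1}$ at the origin is $L(\alpha,\beta)+KY$. By Proposition \ref{proponto} and the implicit function theorem, (\ref{nonlin}) has solutions which tend to zero with $(\eta_3,\eta_4)$.

It remains to show that $Y=0$. Since $Y$ vanishes on $\partial W$, Stokes' theorem and (\ref{bianchi}) give
\begin{equation*}
\int_W\bigl(\Theta(\varphi')-\psi'\bigr)\wedge d(Y\hook\varphi')=0 .
\end{equation*}
Substituting (\ref{nonlin}) and $d(Y\hook\varphi')=KY+\Lie_Y(\varphi'-\varphi)$, we find
\begin{equation*}
\|KY\|_0^2\le c\,\|\varphi'-\varphi\|_{C^1}\|Y\|_1\|KY\|_0 .
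\end{equation*}
However, $\|Y\|_1\le c\,\|KY\|_0$ by Korn's inequality. So $Y=0$ once $\varphi'$ is close enough to $\varphi$, and then $\Theta(\varphi')=\psi'$.
\end{proof}

\section{Existence of torsion-free $G_2$-structures}\label{secG2}

Theorem \ref{thmopen} is local, but Proposition \ref{propimm} allows us to apply it at the origin of $H^3\times H^4$. From there, every other pair of classes can be reached by scaling.

\begin{theorem}\label{thmG2}
\leavevmode
\begin{enumerate}
\item Every $G_2$-structure on an open $7$-manifold is homotopic to a torsion-free one with holonomy $G_2$.
\item Let $W$ be a compact connected $7$-manifold with non-empty boundary, and let $a\in H^3(W,\R)$ and $b\in H^4(W,\R)$ be arbitrary. Then every $G_2$-structure on $W$ is homotopic to a smooth torsion-free one with holonomy $G_2$ such that $[\varphi]=a$ and $[\psi]=b$.
\end{enumerate}
\end{theorem}

\begin{proof}
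The structure $u^*\varphi_Z$ of Proposition \ref{propimm} is locally isomorphic to $\varphi_Z$. So it is torsion-free with holonomy $G_2$, which proves the first part.

For the second part, attach an open collar to $W$ to obtain an open manifold $M$, extend the given structure, and apply Proposition \ref{propimm}. By Lemma \ref{lemtarget}, $u^*\varphi_Z$ satisfies the assumptions of Section \ref{secdef}, and both of its classes are zero. So for small $\lambda>0$, Theorem \ref{thmopen} gives a torsion-free structure $\varphi'$ on $W$ with classes $(\lambda^3a,\lambda^4b)$, as close to $u^*\varphi_Z$ in $C^3$ as we wish. In particular, it is homotopic to $u^*\varphi_Z$ and has holonomy $G_2$. Since $\Theta(\lambda^{-3}\varphi')=\lambda^{-4}\Theta(\varphi')$, the structure $\lambda^{-3}\varphi'$ has classes $(a,b)$.

To make this structure smooth, note that it is real analytic in the atlas of harmonic coordinates on the interior of $W$, and that this atlas is $C^3$-compatible with the original one. Take an embedding of $W$ into its interior that is obtained by shrinking a collar. Approximate it in $C^1$ by an embedding that is smooth as a map from the original atlas to the new one. The pull-back of $\lambda^{-3}\varphi'$ by this embedding is smooth, and has the same homotopy class, cohomology classes and holonomy.
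\end{proof}

\begin{corollary}\label{corclosed}
Let $M$ be a closed connected $7$-manifold, $B\subset M$ a smoothly embedded open ball, $a\in H^3(M,\R)$ and $b\in H^4(M,\R)$. Then every $G_2$-structure on $M$ is homotopic to a co-closed one with $[\psi]=b$, whose restriction to $M\setminus B$ is torsion-free, has holonomy $G_2$, and has $[\varphi]=a|_{M\setminus B}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thmG2} to the complement $W$ of a smaller concentric ball, and extend the homotopy to $M$. The resulting $4$-form on $W$ represents $b|_W$, so it extends to a closed form $\Omega$ in the class $b$. Now apply Proposition \ref{propcc} with $A=M\setminus B$.
\end{proof}

\section{Co-closed $G_2$-structures and holonomy $\Spin(7)$}\label{secspin}

Let $M$ be an open oriented $8$-manifold and fix $c\in H^4(M,\R)$. By a \emph{pair} we mean a family $(\Phi_p,\Omega_p)$, $p\in P$, in which $\Phi_p$ is a $\Spin(7)$-structure on $M$ and $\Omega_p$ is a closed $4$-form in the class $c$, such that $\Phi_p=\Omega_p$ on all of $M$ for $p$ near $\partial P$. The pair is \emph{solved near} a compact set $W$ if $\Phi_p=\Omega_p$ on a neighbourhood of $W$ that is independent of $p$. We usually suppress $p$.

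We will enlarge the solved region one handle at a time. The first step is to solve the equation to high order along the core of the handle, and this is where co-closed $G_2$-structures enter.

\begin{lemma}\label{lemjet}
Suppose a pair is solved near $W$. Let $D\subset M$ be an embedded closed disc of dimension at most $7$, and let $n\geq1$. After a homotopy of $\Phi$ and an exact change of $\Omega$, both trivial near $W$ and near $\partial P$, the form $\Phi-\Omega$ vanishes to order $n$ along $D$.
\end{lemma}

\begin{proof}
Identify a neighbourhood of $D$ with $\Sigma\times\R$, where $\Sigma=\R^7$ contains $D$, and let $t$ be the last coordinate. We extend tensors from $\Sigma$ independently of $t$. Below, $\kappa$ denotes a compactly supported cut-off function that equals $1$ near $D$. We take its support close enough to $\Sigma$ that a tensor which vanishes near $W\cap\Sigma$ gives, after multiplication by $\kappa$, a tensor which vanishes near $W$.

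Apply Proposition \ref{propcc} to the pull-backs of $\Phi$ and $\Omega$ to $\Sigma$, with $A=W\cap\Sigma$. This gives a $3$-form $\beta$ and a homotopy $\psi_s$, $s\in[0,1]$, which we may take to be smooth in $s$. The positive $4$-forms are a single $GL(7,\R)$-orbit. So we can write $\psi_s=g_s^*\psi_0$ for automorphisms $g_s$ of $T\Sigma$, with $g_0=1$, and with $g_s=1$ wherever the homotopy is constant. Let $g_s$ fix $\partial_t$, and replace $\Phi$ by $g_{\kappa}^*\Phi$ and $\Omega$ by $\Omega+d(\kappa\beta)$. The two forms now have the same pull-back to $\Sigma$ near $D$.

Suppose inductively that near $D$
\begin{equation*}
\Phi-\Omega=t^jE+O(t^{j+1}),\qquad j\geq0.
\end{equation*}
By (\ref{split}), along $\Sigma$ we can write uniquely $E=S\cdot\Phi+dt\wedge e$, where $S$ is a traceless symmetric endomorphism and $e$ is a $3$-form on $\Sigma$. For $j=0$ we have $S=0$, by the previous paragraph. Replace $\Phi$ and $\Omega$ by
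\begin{equation*}
\exp(-\kappa t^jS)^*\Phi\qquad\text{and}\qquad \Omega+\tfrac1{j+1}\,d(\kappa t^{j+1}e).
\end{equation*}
Then $\Phi-\Omega=O(t^{j+1})$ near $D$. The corrections vanish near $W$ and near $\partial P$, because $E$ does. The lemma follows after $n$ steps.
\end{proof}

The second step removes the remaining error. The condition for a $4$-form to lie in $\mathcal A$ is an underdetermined elliptic equation for its potential, so in contrast with Section \ref{secdef} there is no compatibility condition.

\begin{lemma}\label{lemcorrect}
Let $\Phi_p$ be $\Spin(7)$-structures on $M$, let $U\subset M$ be a compact domain with smooth boundary, and let $k\geq1$ and $0<\gamma<1$. For any family of smooth $4$-forms $\eta_p$ that is sufficiently small in $C^{k,\gamma}(U)$, there is a family of smooth $3$-forms $\alpha_p$ such that $\Phi_p+\eta_p+d\alpha_p$ is a $\Spin(7)$-structure on $U$, and
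\begin{equation*}
\|\alpha_p\|_{C^{k+1,\gamma}}\le C\|\eta_p\|_{C^{k,\gamma}} .
\end{equation*}
The constant $C$ does not depend on $\eta$ or $p$.
\end{lemma}

\begin{proof}
Near $\Phi$, the orbit $\mathcal A$ is a graph over its tangent space. So for small $\zeta$, we have $\Phi+\zeta\in\mathcal A$ if and only if $\pi_{27}\zeta=Q(\zeta)$, where $Q$ is a smooth fibrewise map that vanishes to second order. We set $\alpha=d^*w$, with $w$ a section of $\Lambda^4_{27}$, and solve
\begin{equation}\label{spineq}
\pi_{27}dd^*w=-\pi_{27}\eta+Q(\eta+dd^*w),\qquad w|_{\partial U}=0 .
\end{equation}
Since $w$ is self-dual, $|\xi\hook w|^2=\frac12|\xi|^2|w|^2$. Hence $\pi_{27}dd^*$ is formally self-adjoint with principal symbol $\frac12|\xi|^2$.

If $w$ is in the kernel of the Dirichlet problem, then $d^*w=0$, and so also $dw=0$. The extension of $w$ by zero is then closed and co-closed on the connected manifold $M\neq U$, and vanishes by unique continuation \cite{AKS}. The Dirichlet problem is therefore an isomorphism from $C^{k+2,\gamma}$ to $C^{k,\gamma}$, uniformly in $p$ since $P$ is compact. The implicit function theorem gives a unique small solution of (\ref{spineq}), with the stated bound. By elliptic regularity it is smooth, and depends continuously on $p$ in $C^\infty$.
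\end{proof}

As $M$ is open, it has a proper Morse function that is bounded below, has distinct critical values and has no local maxima \cite{Phillips}. Choose regular sublevel sets $W_0\subset W_1\subset\cdots$ which exhaust $M$, with at most one critical point between consecutive ones.

\begin{proposition}\label{propstep}
Suppose a pair is solved near $W_j$, and let $k\geq1$ and $\delta>0$. Then there is a pair solved near $W_{j+1}$, whose $\Spin(7)$-structure is obtained from $\Phi$ by a homotopy which is constant near $\partial P$ and stays within $\delta$ of $\Phi$ in $C^k(W_j)$.
\end{proposition}

\begin{proof}
Let $D$ be the core of the handle attached to $W_j$, or the empty set if there is no critical point. Since $\dim D\le7$, we may assume by Lemma \ref{lemjet} that $\Phi-\Omega$ vanishes to order $k+2$ along $D$. Let $\chi_\varepsilon$ equal $1$ within distance $\varepsilon$ of $D$ and vanish beyond distance $2\varepsilon$, with $i$-th derivatives $O(\varepsilon^{-i})$. Then
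\begin{equation*}
\eta=\chi_\varepsilon(\Omega-\Phi)\qquad\text{satisfies}\qquad \|\eta\|_{C^{k+1}}=O(\varepsilon).
\end{equation*}
Also, $\Phi+\eta=\Omega$ on a neighbourhood $V$ of $W_j\cup D$.

Apply Lemma \ref{lemcorrect} on $U=W_{j+2}$. This domain and the constant in the lemma do not depend on $\varepsilon$, so for small $\varepsilon$ we obtain $\alpha$ with $\|\alpha\|_{C^{k+1}}=O(\varepsilon)$. Let $\kappa$ be a cut-off function supported in the interior of $U$ and equal to $1$ near $W_{j+1}$, and shrink $V$ so that $\kappa=1$ on $V$. With $\Pi$ denoting the fibrewise nearest point projection to $\mathcal A$, set
\begin{equation*}
\Phi^s=\Pi\bigl(\Phi+s\kappa(\eta+d\alpha)\bigr),\qquad \Omega^1=\Omega+d(\kappa\alpha).
\end{equation*}
The homotopy $\Phi^s$ is $O(\varepsilon)$-close to $\Phi$ in $C^k$, and $\Phi^1=\Omega^1$ on $V$. For $p$ near $\partial P$ we have $\eta=0$ and $\alpha=0$, so nothing has changed.

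Finally, by Morse theory there is a compactly supported isotopy $h_s$ of $M$, equal to the identity near $W_j$, with $h_1(W_{j+1})\subset V$. Choose a continuous function $\tau:P\to[0,1]$ that vanishes near $\partial P$, and equals $1$ at every $p$ for which $\Phi^1_p$ and $\Omega^1_p$ do not agree on all of $M$. Pulling back by $h_{s\tau(p)}$ completes the homotopy.
\end{proof}

We can now prove the $h$-principle.

\begin{theorem}\label{thmspin}
Let $M$ be an open oriented $8$-manifold and $c\in H^4(M,\R)$. The inclusion of the space of torsion-free $\Spin(7)$-structures with $[\Phi]=c$ into the space of all $\Spin(7)$-structures on $M$ is a weak homotopy equivalence, for the weak $C^\infty$ topology. Moreover, every $\Spin(7)$-structure is homotopic to a torsion-free one in the class $c$ whose holonomy is $\Spin(7)$.
\end{theorem}

\begin{proof}
We must show that a family $\Phi_p$ which is torsion-free and in the class $c$ on $\partial P$ can be deformed, relative to $\partial P$, to a family which has these properties for all $p$. After reparametrizing $P$, we may assume that they hold near $\partial P$. Interpolating linearly between $\Phi_p$ and a fixed representative of $c$ then gives a pair.

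Take $W_0=\emptyset$ and apply Proposition \ref{propstep} for $j=0,1,2,\dots$, with $k=j+2$ and $\delta=\delta_j$. If the $\delta_j$ decrease fast enough, the resulting structures converge in $C^\infty$ on compact sets, uniformly in $p$, and stay in a compact subset of $\mathcal A$ over each $W_j$. The concatenated homotopies then extend continuously to the limit. On $W_j$, all terms of the sequence from the $j$-th onwards are closed and have the periods of $c$. Hence the limit is torsion-free and lies in the class $c$.

For the last statement, let $P$ be a point and let $W_0$ be a small ball around the minimum of the Morse function. After a homotopy, $\Phi$ agrees near $W_0$ with a piece of the Bryant--Salamon structure of holonomy $\Spin(7)$ \cite{BryantSalamon}. After an exact change, so does $\Omega$. Now proceed as before. If $\sum\delta_j$ is small enough, the limit is $C^2$-close to this structure on $W_0$, so its holonomy is $\Spin(7)$.
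\end{proof}

An open spin $8$-manifold has the homotopy type of a complex of dimension at most $7$. So it has a nowhere vanishing positive spinor, and hence a $\Spin(7)$-structure. Together with Theorem \ref{thmG2}, this gives the following.

\begin{corollary}
An open manifold of dimension $7$ or $8$ admits a metric with holonomy $G_2$ or $\Spin(7)$, respectively, if and only if it is spin.
\end{corollary}

\begin{corollary}\label{corbound}
Every $G_2$-structure on a closed connected $7$-manifold is homotopic to the co-closed $G_2$-structure induced on the boundary of a compact $8$-manifold with holonomy $\Spin(7)$.
\end{corollary}

\begin{proof}
By \cite{CN}, the given structure is induced on the boundary of a compact $8$-manifold $W$ with a $\Spin(7)$-structure, and we may take $W$ to be connected. Attach an open collar, apply Theorem \ref{thmspin}, and restrict to $W$.
\end{proof}

\section{Concluding remarks}

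We have shown that on an open manifold the torsion of a $G_2$- or $\Spin(7)$-structure can always be removed by a homotopy. The conclusion cannot include completeness, since by the splitting theorem a complete Ricci-flat manifold has at most two ends. It also fails on closed manifolds, where a structure with holonomy $G_2$ must satisfy
\begin{equation*}
\int_M\varphi\wedge\psi>0,\qquad \int_Mp_1(M)\wedge\varphi<0 .
\end{equation*}
Corollary \ref{corclosed} shows that these restrictions, and any others, disappear as soon as one ball is removed. It also gives initial data for the flow (\ref{coflow}), in every homotopy class and every cohomology class, whose torsion is supported in a ball. It would be interesting to know how the obstructions to convergence show up along the flow from such data.

Our results in dimension $7$ are weaker than those in dimension $8$. We do not know whether torsion-free $G_2$-structures satisfy the parametric $h$-principle, or whether $[\varphi]$ and $[\psi]$ can be prescribed on open manifolds of infinite topological type. The difficulty is the compatibility condition $K^*e=0$, which is destroyed by the cut-off used in Proposition \ref{propstep}. Another question is which co-closed $G_2$-structures bound in the sense of Corollary \ref{corbound} if the boundary is required to be mean convex. In that case comparison geometry applies, and we expect much of the flexibility to be lost.

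\end{document}
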